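\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\hess}{\mathrm{Hess}\,}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\begin{center}
\Large\textbf{On the Martin boundary of manifolds\\ of unbounded negative curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\small
\noindent\textbf{Abstract:} We determine which cones of positive harmonic functions occur on Cartan-Hadamard manifolds of dimension $n\ge4$ and curvature $K\le-1$, when no lower curvature bound is imposed. Every metrizable Choquet simplex is the set of normalized positive harmonic functions of such a manifold. Hence the minimal Martin boundary can be any nonempty Polish space, and it can be any nonempty compact metrizable space with any fully supported harmonic measure. In particular, the positive harmonic functions can span a space of any finite dimension, one included. The proof steers harmonic measure by prescribing the volume density of a family of horospheres.
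\normalsize

\section*{Introduction}

The positive harmonic functions of a connected Riemannian manifold $M$, normalized by $u(o)=1$ at a base point, form a compact convex set $\cH(M)$ for locally uniform convergence. It is a metrizable \emph{Choquet simplex}: each of its elements is the barycenter of exactly one probability measure carried by the extreme points. These points make up the \emph{minimal Martin boundary}, and the measure which represents the constant $1$ is the \emph{harmonic measure}.

For Cartan-Hadamard manifolds of pinched negative curvature this simplex is known. M.~Anderson and D.~Sullivan solved the Dirichlet problem at infinity (cf. \cite{Anderson,Sullivan}), and M.~Anderson and R.~Schoen identified the Martin boundary with the sphere at infinity (cf. \cite{AS}, and \cite{Ancona1} for an extension). Thus $\cH(M)$ is always the simplex of probability measures on a sphere. For surfaces the upper bound $K\le-1$ suffices, since they are conformal to the disc.

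What this upper bound alone implies in higher dimension is an old problem. R.~Greene and H.~Wu conjectured that there is always a nonconstant bounded harmonic function, even under a weaker upper bound, and Wu asked for global coordinates made of such functions (cf. \cite{GW,Wu} and the introduction of \cite{ATU}). The Dirichlet problem remains solvable if the curvature does not decrease too fast (cf. \cite{Hsu}), but A.~Ancona and A.~Borb\'ely found examples where it is not (cf. \cite{Ancona2,Borbely}). These examples still have many bounded harmonic functions: M.~Arnaudon, A.~Thalmaier and S.~Ulsamer showed that the Poisson boundary of Borb\'ely's manifold is two-dimensional (cf. \cite{ATU}). Recently, a K\"ahler manifold with $K\le-1$ and no nonconstant bounded \emph{holomorphic} function was constructed in \cite{OpenAI}; it has large dimension, and the statement does not concern harmonic functions.

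We show that, from dimension $4$ on, the bound $K\le-1$ puts no restriction on $\cH(M)$: \emph{every metrizable Choquet simplex occurs} (\emph{Theorem \ref{thm_main}}). The minimal Martin boundaries of these manifolds are therefore exactly the nonempty Polish spaces, and on a compact one we can also prescribe the harmonic measure, provided it has full support (\emph{Corollary \ref{cor_boundary}}). Finite simplices give manifolds with exactly $m$ independent positive harmonic functions, for each $m\ge1$ (\emph{Corollary \ref{cor_finite}}); the case $m=1$ contradicts the Greene-Wu conjecture. Our method does not apply in dimension $3$. In \S3 we deform a hyperbolic end so that positive harmonic functions lose their dependence on one boundary coordinate (\emph{Proposition \ref{prop_end}}). In \S4 we combine this with a change of coordinates at infinity, and extend a geodesic ball so that only a prescribed finite family of harmonic functions survives (\emph{Proposition \ref{prop_extension}}). The theorem follows in \S5 by iteration.

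A related work is that of P.~Castillon and A.~Sambusetti \cite{CS} on manifolds whose horospheres have constant mean curvature. They control the volume density by means of second fundamental forms, and read the potential theory from it: horospherical means of harmonic functions nearly solve an ordinary differential equation (\S3.4 there), and the measures at infinity are computed from the density (\S5.1 there). We use their argument on horospherical means in Lemma \ref{lem_means}, and the volume density also appears in Lemma \ref{lem_collar}. Warping a fibre over the hyperbolic plane so as to push Brownian paths sideways is the idea of Ancona and Borb\'ely. The new tool, proved in section 2, is that \emph{two} competing fibres can bring these paths together. The first section contains notations and standard facts.

\section{Notations}

Throughout, $n\ge4$, $\Delta=\operatorname{div}\nabla$, and a \emph{CH-manifold} is a complete, simply connected $n$-manifold of nonpositive sectional curvature $K$, with a base point $o$. We write $\|\cdot\|_Q$ for the uniform norm on a set $Q$. We fix a smooth nondecreasing function $\lambda$ on $\R$ with $\lambda=0$ on $]-\infty,0]$, $\lambda(1-t)=1-\lambda(t)$ and $\lambda'\le\frac32$.

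A positive harmonic function on a unit ball centered at $p$ satisfies $|\nabla u|(p)\le Cu(p)$, where $C$ depends only on $n$ and on a lower bound for the Ricci curvature of the ball (cf. \cite{CY}). We call $c_n$ the constant for curvature $-1$. Consequently, normalized positive harmonic functions on domains which exhaust $M$ subconverge to an element of $\cH(M)$. This remains true for a sequence of metrics which eventually coincide with that of $M$ on each compact set.

\subsubsection*{Warped products}

We write the hyperbolic plane $\Hy^2$ as $\R^2$ with the metric $g_2=dr^2+\ex^{2r}dx^2$, and we call $\Delta_2$ its Laplacian. Given positive functions $f_1,\dots,f_{n-2}$ of $(r,x)$, the Laplacian of $g=g_2+\sum f_j^2dy_j^2$ is
\begin{equation}\label{eq_laplacian}
\Delta=\cL+\sum_j f_j^{-2}\partial_{y_j}^2,\qquad \cL=\Delta_2+\nabla\log(f_1\cdots f_{n-2}).
\end{equation}

\begin{prop}\label{prop_warped}
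If $\hess f_j\ge\frac14f_jg_2$ for all $j$, and $\langle\nabla f_i,\nabla f_j\rangle\ge\frac14f_if_j$ for $i\ne j$, then $g$ has curvature $K\le-\frac14$.
\end{prop}
\begin{proof}
The curvature operator preserves the orthogonal subspaces $\Lambda^2T\Hy^2$, $T\Hy^2\wedge\partial_{y_j}$ and $\R\,\partial_{y_i}\wedge\partial_{y_j}$. By the formulas of \cite{BO}, it is given on them by $-1$, $-\hess f_j/f_j$ and $-\langle\nabla f_i,\nabla f_j\rangle/f_if_j$.
\end{proof}

\subsubsection*{Hyperbolic ends}

A CH-manifold $M$ has a \emph{hyperbolic end} if, after scaling, the complement of a compact set is isometric to the complement of a ball in $\Hy^n$. Identify the sphere at infinity conformally with $\R^{n-1}\cup\{\infty\}$, and write $(x,y)\in\R\times\R^{n-2}$ for the points of $\R^{n-1}$. The metric of the end is then $dr^2+\ex^{2r}(dx^2+|dy|^2)$. After a dilation of $(x,y)$, the removed ball lies in $\{r<-1\}$. For $c\ge0$, the set $\{r\le c\}$ is understood to contain the compact part of $M$.

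Let $u\ge0$ be harmonic on $M$, and let $\zeta$ be a cutoff function supported in the end and equal to $1$ near infinity. Adding to $\zeta u$ the Green potential in $\Hy^n$ of $\Delta(\zeta u)$, we get a harmonic function $\tilde u$ on $\Hy^n$ such that $\tilde u-u\to0$ at infinity. By the minimum principle $\tilde u\ge0$, so $\tilde u$ is the Poisson integral of a nonnegative generalized function $u_\infty$ on the sphere, which we call the \emph{trace} of $u$. Its product with a smooth measure is a finite measure. In the sense of distributions, $u_\infty$ is the limit of the restrictions of $u$ to large concentric spheres, and on $\R^{n-1}$ it is the limit of $u(r,\cdot)$ as $r\to\infty$. The trace of a bounded function is bounded.

\section{Convex curves in the hyperbolic plane}

The gradient flow of a function with convex level curves spreads these curves out. The sum of two such gradients, on the contrary, can concentrate an arbitrarily long horocyclic arc.

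\begin{lem}\label{lem_sweep}
For every $b\ge1$ there exist $c>b$ and a smooth function $w$ on $\Hy^2$ such that:
\begin{enumerate}
\item $\partial_rw>0$, $w=r$ for $r\le b$, $w-r$ is constant for $r\ge c$, and $\partial_xw=0$ for $|x|$ large;
\item $\hess w$ is positive definite on $\ker dw$;
\item the integral curves of $Z=\nabla w+(n-3)\nabla r$ issuing from $\{b\}\times[-b,b]$ reach $\{r=c\}$ with abscissae in an interval of length $\ex^{-c}/b$.
\end{enumerate}
\end{lem}

The level curves of $w$ will form a front which travels to the right and collects the integral curves. Then $\nabla r$ takes over, at a place where it is almost tangent to the front.

\begin{proof}
By an isometry $(r,x)\mapsto(r+t,\ex^{-t}x)$ we may start from $\{-1\}\times[-R,R]$, with $R=b\ex^{b+1}$. Let $L$ be large and $\eta=\ex^{-2L}$. Define $P$ by $P=0$ on $]-\infty,-\eta]$ and
$$P'(t)=\lambda\Bigl(\frac{t+\eta}{2\eta}\Bigr)\bigl(1-\lambda(t-\tfrac12)\bigr).$$
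Then $P(t)=t$ on $[\eta,\frac12]$, $P=1$ on $[\frac32,\infty[$, $0\le P'\le1$ and $P''\ge-\frac32$. Put
\begin{align*}
\sigma(s)&=-R-2+(L/3+R+2)\lambda(s-1),\\
\Theta(s,x)&=\eta\ex^{-2s}+\bigl(1-\lambda(s-3)\bigr)\bigl[1-\lambda(s)+\lambda(s)P(x-\sigma(s))\bigr].
\end{align*}
We have $\Theta_s<0$, $0\le\Theta_x\le1$ and $\Theta_{xx}\ge-\frac32$, and $\Theta_x=0$ if $s\notin[0,4]$ or $|x|$ is large. The equation
$$\Theta(s,x)=\ex^{-2r}$$
defines a smooth function $s(r,x)$ with $s_r>0$ and $s_x/s_r=\frac12\ex^{2r}\Theta_x$. It is a negative function of $r$ alone for $r\le-1$, and $s=r-L$ for $r\ge L+4$.

We take $w=\Phi(s)$ with $\Phi'>0$. We require $w=r$ where $s\le0$, and $\Phi'=1$ on $[5,\infty[$, so that the first point holds with $c=L+5$. As $s_r$ lies between two positive constants on $\{1\le s\le4\}$, we can also require that $\vartheta=w_r/(w_r+n-3)$ satisfy
$$\vartheta\ge\tfrac34\ \text{ where }1\le s\le2,\qquad \vartheta\le\eta\ \text{ where }3\le s\le4.$$

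The curve $\{s=s_1\}$ is the zero set of $E=\Theta(s_1,x)-\ex^{-2r}$, and along it $dE$ is a positive multiple of $dw$. The components of $\hess E$ are $E_{rr}$, $E_{rx}-E_x$ and $E_{xx}+\ex^{2r}E_r$. On the tangent vector $X=\partial_x-\frac12\ex^{2r}\Theta_x\partial_r$ we find
$$\hess E(X,X)=\Theta_{xx}+2\ge\tfrac12,$$
which gives the second point.

Along an integral curve of $Z$ both $r$ and $s$ increase, and
\begin{equation}\label{eq_slope}
\frac{dx}{dr}=\frac12\,\vartheta\,\Theta_x\in[0,\tfrac12].
\end{equation}
Take the curve issuing from a point of $\{-1\}\times[-R,R]$, and call $r_j$ the value of $r$ at which $s=j$. As $x\ge-R$, we have $\Theta>1$ while $s\le1$, so $r_1<0$. For $1\le s\le3$,
\begin{equation}\label{eq_front}
\ex^{-2r}=\eta\ex^{-2s}+P(x-\sigma(s)).
\end{equation}
If moreover $1\le r\le L-1$, then $\eta<P(x-\sigma)<\frac12$; hence $\eta<x-\sigma<\frac12$ and $\Theta_x=1$. If we had $r_2\ge L-1$, integrating (\ref{eq_slope}) over $[1,L-1]$ would give
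$$-R+\tfrac38(L-2)\le x(L-1)\le L/3+\tfrac12,$$
which is false for large $L$. So $r_2<L-1$. Since $\sigma=L/3$ on $[2,3]$, equation (\ref{eq_front}) gives $x(r_2)>L/3$, and then (\ref{eq_slope}) gives $r_2>2L/3-2R-1$. Using (\ref{eq_front}) again,
$$P\bigl(x(r_3)-L/3\bigr)\le\ex^{-2r_2}\le\tau:=\ex^{-4L/3+4R+2}.$$
As $\eta<\tau<\frac12$, it follows that $x(r_3)\le L/3+\tau$. Afterwards $dx/dr\le\eta$. Thus all our curves reach $r=L+5$ with $L/3\le x\le L/3+\tau+(L+5)\eta$. The length of this interval is $o(\ex^{-L})$, which proves the third point for $L$ large.
\end{proof}

\begin{rem}
The choice of $\vartheta$ is possible because $n-3>0$. This is where dimension $3$ is excluded.
\end{rem}

\section{Deformations of a hyperbolic end}

In this section $M$ is a CH-manifold with a hyperbolic end of curvature $-1$, with coordinates $(r,x,y)$ as in \S1.

\subsection{The deformed metrics}

Let $b\ge n+5$ be an integer, and let $c,w,Z$ be given by Lemma \ref{lem_sweep}. For $\Lambda\ge1$ define $A(r)$ by
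$$A=1+(\Lambda-1)\lambda(r-b+3)\ \ (r\le c+2),\qquad
\frac1A=\frac1\Lambda+\Bigl(1-\frac1\Lambda\Bigr)\lambda\Bigl(\frac{r-c-2}{2}\Bigr)\ \ (r\ge c+2).$$
Thus $A=\Lambda$ on $[b-2,c+2]$, and $A=1$ outside $[b-3,c+4]$. Since $(1/A)'\le\frac34$, we have $A'+A^2\ge\frac14$. Let $F(r)$ be the solution of $F'=AF$ which equals $\ex^r$ for $r\le b-3$, and let $f=F\ex^{\Lambda(w-r)}$. We call $M_{b,\Lambda}$ the manifold $M$ with the metric on $\{r\ge0\}$ replaced by
$$dr^2+\ex^{2r}dx^2+f^2dy_1^2+F^2(dy_2^2+\dots+dy_{n-2}^2).$$
The metric is unchanged for $r\le b-3$, and has curvature $-1$ for $r\ge c+4$.

\begin{lem}\label{lem_metric}
For $\Lambda$ large, $M_{b,\Lambda}$ is a CH-manifold with $K\le-\frac14$ on $\{r\ge0\}$. Moreover $f,F\ge\ex^r$, and $f,F\ge\ex^\Lambda$ for $r\ge b-1$. The operator $\cL$ of (\ref{eq_laplacian}) satisfies
$$\cL=\Delta_2+AZ,\qquad \cL r\ge3.$$
\end{lem}
\begin{proof}
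We have $\hess F/F=(A'+A^2)dr^2+A\ex^{2r}dx^2\ge\frac14g_2$. For $r\le b$ and for $r\ge c$, the ratio $f/F$ is constant. On $\{b\le r\le c\}$, $f$ is a constant multiple of $\ex^{\Lambda w}$, so
$$\hess f/f=\Lambda(\hess w+\Lambda\,dw^2),\qquad \partial_r\log f=\Lambda w_r.$$
Since $w$ is independent of $x$ for $|x|$ large, compactness and Lemma \ref{lem_sweep} give $\hess f\ge fg_2$ and $\Lambda w_r\ge1$ there, for $\Lambda$ large. So $\partial_r\log f\ge1$ everywhere, and $\langle\nabla f,\nabla F\rangle\ge fF$. Proposition \ref{prop_warped} applies. The remaining formulas are immediate, and the new metric is complete because it dominates the old one.
\end{proof}

From now on $\Lambda$ is as in this lemma. Let $\psi(r,x)$ be the abscissa at which the integral curve of $Z$ through $(r,x)$ crosses $\{r=c\}$. Then $(r,\psi)$ are smooth global coordinates on $\Hy^2$, independent of $\Lambda$. We have $Z\psi=0$, and $\psi=x$ when $r\ge c$ or $|x|$ is large; for $r\le b$, $\psi$ does not depend on $r$.

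Let $u\in\cH(M_{b,\Lambda})$. The point $(0,x,y)$ is joined to $o$ within $\{r\le0\}$ by a path of length at most $C+2\log(1+|x|+|y|)$. The gradient estimate therefore gives
\begin{equation}\label{eq_growth}
u\le C(1+|x|+|y|)^N\qquad\text{for }0\le r\le b-4,
\end{equation}
with $C,N$ independent of $u$ and $\Lambda$, and also of $b$ when $r=0$. In the same way, $u$ and its derivatives grow polynomially on any bounded range of $r\ge0$, with constants which may depend on $\Lambda$. This justifies the integrations by parts below. Finally,
\begin{equation}\label{eq_lipschitz}
|\partial_xu|\le\ell u\quad\text{at }r=c+5,\qquad\text{where }\ell=c_n\ex^{c+5}.
\end{equation}

\subsection{Horospherical means}

For a weight $\phi$ on $\R^{n-1}$ put $V_\phi(r)=\int u(r,x,y)\phi(x,y)\,dx\,dy$. The following is a weighted form of the argument of \cite[\S3.4]{CS}.

\begin{lem}\label{lem_means}
For $\phi\in C_c^\infty(\R^{n-1})$ there is a constant $C$, independent of $b$, $\Lambda$ and $u\in\cH(M_{b,\Lambda})$, such that $|V_\phi|\le C$ and $|V_\phi'|\le C\ex^{-2r}$ on $[0,b]$.
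\end{lem}
\begin{proof}
For $0\le r\le b$ the volume density of the horospheres is $J=\ex^rF^{n-2}$, and $J'/J\ge3$. Since $u$ is harmonic,
$$(JV_\phi')'=-J\int u\,(\ex^{-2r}\partial_x^2\phi+F^{-2}\Delta_y\phi)\,dx\,dy.$$
Let $\phi_0=\sech x\prod_j\sech y_j$. For $\phi\in C_c^\infty$, and also for $\phi=\phi_0$, the function $\phi$ and its second derivatives are bounded by $C\phi_0$. Using the gradient estimate at $r=0$, we get
$$|V_\phi'(r)|\le C\ex^{-3r}V_{\phi_0}(0)+C\int_0^r\ex^{-3(r-t)}\ex^{-2t}V_{\phi_0}(t)\,dt\le C'\ex^{-2r}\max_{[0,r]}V_{\phi_0}.$$
For $\phi=\phi_0$, Gronwall's lemma and (\ref{eq_growth}) show that $V_{\phi_0}$ is uniformly bounded. The general case follows.
\end{proof}

We also need a bound across the whole deformed region. Put
$$T=\{b-5\le r\le c+5\}\subset\Hy^2,\qquad U_0(r,x)=\int u(r,x,y)\prod_j\sech y_j\,dy.$$

\begin{lem}\label{lem_apriori}
There are $\delta\in]0,1[$ and $C$, independent of $\Lambda$ and $u$, such that the function $W=\ex^{-r}\cosh(\delta\psi)$ satisfies $\cL W\le-\frac32W$ and $U_0\le CW$ on $T$.
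\end{lem}
\begin{proof}
As $|\sech''|\le\sech$ and $(n-2)\ex^{-2r}\le1$ on $T$, equation (\ref{eq_laplacian}) gives $|\cL U_0|\le U_0$ on $T$.

We first bound $U_0$ on the side $r=c+5$. For $z\in\R$, let $B=\ex^{\gamma r}\sech(\ell(\psi-z))$. Since $Z\psi=0$, $Zr>0$ and the derivatives of $\psi$ are bounded on $T$,
$$\cL B\ge\Delta_2B\ge(\gamma^2-C\gamma-C)B\ge B$$
for a large $\gamma$, independent of $z$ and $\Lambda$. So $B_1=B-\ex^{\gamma(b-5)}$ is a subsolution of $\cL-1$, and it is nonpositive for $r=b-5$ and for $|x|$ large. By (\ref{eq_lipschitz}) we have $U_0(c+5,x)\ge\frac12U_0(c+5,z)\sech(\ell(x-z))$. The maximum principle gives
$$U_0\ge\tfrac12\ex^{-\gamma(c+5)}U_0(c+5,z)B_1\quad\text{on }T.$$
Evaluate this at the point where $r=b-4$ and $\psi=z$. With (\ref{eq_growth}) we obtain $U_0(c+5,z)\le C(1+|z|)^N$, uniformly in $\Lambda$.

Next, $Z\psi=0$ gives $\cL W=(1-\cL r+O(\delta))W$, uniformly in $\Lambda$, so $\cL W\le-\frac32W$ for small $\delta$. The quotient $U_0/W$ tends to $0$ as $|x|\to\infty$, and it is uniformly bounded on both sides of $T$. At an interior maximum, with value $\mu>0$, we would have $0\ge\cL(U_0-\mu W)\ge\frac12U_0$, which is impossible.
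\end{proof}

\subsection{Loss of a variable}

Put $I(\phi)=\int_{b-1}^bV_\phi(r)\,dr$, and write $\chi_h=\chi(\cdot-h)$.

\begin{lem}\label{lem_invariance}
Let $\chi\in C_c^\infty(\R)$ and $\varphi\in C_c^\infty(\R^{n-2})$ be nonnegative, with $\chi$ and $\chi_h$ supported in $[-b,b]$. If $\Lambda$ is large enough, every $u\in\cH(M_{b,\Lambda})$ satisfies
$$I(\chi_h\otimes\varphi)\le\exp(c_n\ex^5/b)\,I(\chi\otimes\varphi)+1/b.$$
\end{lem}
\begin{proof}
Suppose this fails for functions $u_\Lambda$, along a sequence $\Lambda\to\infty$. Put $U_\Lambda=\int u_\Lambda\varphi\,dy$. By Lemmas \ref{lem_metric} and \ref{lem_apriori},
\begin{equation}\label{eq_almost}
0\le U_\Lambda\le CW,\qquad|\cL U_\Lambda|\le C\ex^{-2\Lambda}W\qquad\text{for }b-1\le r\le c+5.
\end{equation}
A subsequence converges weak-$*$ in $L^\infty_{\rm loc}$ to a function $U\ge0$. For $b-1<r<c+2$, the functions $ZU_\Lambda=\Lambda^{-1}(\cL U_\Lambda-\Delta_2U_\Lambda)$ tend to $0$ as distributions. Hence $U=\beta\circ\psi$ there, for some locally bounded function $\beta$.

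For $r\ge c$ the operator $\cL=\partial_r^2+(1+(n-2)A)\partial_r+\ex^{-2r}\partial_x^2$ commutes with the translations of $x$. Moreover
$$\cL(F^{-1})=-\bigl(A'+A+(n-3)A^2\bigr)F^{-1}\le-F^{-1},$$
so $W_1=F(c)F(r)^{-1}\cosh(\delta x)$ is a supersolution of $\cL$. Fix $t\in\R$ and consider
$$v=U_\Lambda(r,x+t)-\ex^{\ell|t|}U_\Lambda(r,x),\qquad c\le r\le c+5.$$
By (\ref{eq_lipschitz}), $v\le0$ for $r=c+5$. By (\ref{eq_almost}), $v\le CW_1$ for $r=c$, and $\cL v\ge-C\ex^{-2\Lambda}W$. Since $v$ grows polynomially in $x$, the maximum principle yields
$$v\le CW_1+C\ex^{-2\Lambda}W.$$
For $r\ge c+1$ we have $W_1\le\ex^{-\Lambda}\cosh(\delta x)$. In the limit, $\beta(x+t)\le\ex^{\ell|t|}\beta(x)$ almost everywhere, for each $t$. So either $\beta=0$, or $\log\beta$ has an $\ell$-Lipschitz representative.

By Lemma \ref{lem_sweep}, $\psi$ maps $[b-1,b]\times[-b,b]$ into an interval of length $\ex^{-c}/b$. On this rectangle, therefore, $\max U\le\exp(c_n\ex^5/b)\min U$. As $\chi$ and $\chi_h$ have the same integral, this contradicts the choice of the $u_\Lambda$.
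\end{proof}

\begin{prop}\label{prop_end}
There are numbers $\Lambda(b)$ such that the manifolds $M_b=M_{b,\Lambda(b)}$ have the following property. If $u_b\in\cH(M_b)$ converges to $u\in\cH(M)$ along a sequence $b\to\infty$, then the restriction of $u_\infty$ to $\R^{n-1}$ is invariant under the translations of $x$.
\end{prop}
\begin{proof}
Enumerate a countable family of triples $(\chi,\varphi,h)$ which approximates every triple uniformly, with uniformly bounded supports. Choose $\Lambda(b)$ so that Lemma \ref{lem_invariance} holds for those of the first $b$ triples which satisfy its support condition. By Lemma \ref{lem_means}, the means of $u_b$ satisfy $|V_\phi(r)-I(\phi)|\le C\ex^{-2r}$ for $0\le r\le b-1$. Letting first $b$ and then $r$ tend to infinity, we get $I(\phi)\to\langle u_\infty,\phi\rangle$. Hence $\langle u_\infty,\chi_h\otimes\varphi\rangle\le\langle u_\infty,\chi\otimes\varphi\rangle$ for the chosen triples, and by density for all triples. Exchanging $\chi$ and $\chi_h$ gives equality.
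\end{proof}

\section{Extension of geodesic balls}

By a \emph{ball} we now mean a closed geodesic ball $\Omega$, centered at $o$, in a CH-manifold with $K<-1$. An \emph{extension} of $\Omega$ is a ball, of radius larger by at least $1$, which contains $\Omega$ isometrically as a concentric ball. The elements of $\cH(\Omega)$ are only defined in the interior.

Let $S=\partial\Omega$, and let $\omega$ be the harmonic measure of $\Omega$ at $o$; it has a smooth positive density. Let $k_z\in\cH(\Omega)$, $z\in S$, be the Poisson kernel, so that
$$u=\int_Sk_z\,u(z)\,d\omega(z)$$
for harmonic functions continuous up to $S$. Each $k_z$ is unbounded. A \emph{partition} of $\Omega$ is a finite family $(v_1,\dots,v_m)$ of harmonic functions, smooth and positive on the closed ball, with sum $1$. We write $\hat v_i=v_i/v_i(o)$. Throughout the section, $Q$ is a compact subset of the interior of $\Omega$ containing $o$, and distances between functions are measured by $\|\cdot\|_Q$.

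\subsection{Attaching a hyperbolic end}

We first show that a hyperbolic end can be attached along any diffeomorphism, with almost no effect on harmonic measure. Rapid warping of this kind is classical, see for instance \cite{FJ}.

\begin{lem}\label{lem_collar}
Let $\Psi:S\to\mathbb S^{n-1}$ be a diffeomorphism. For all large $a$, $\Omega$ is a ball in a CH-manifold $M^a$ with $K<-1$, which has a hyperbolic end of curvature $-a^2$ whose sphere at infinity is identified with $S$ through $\Psi$. Every harmonic function $u\ge0$ on $M^a$ satisfies
$$\Bigl\|u-\int_Sk_z\,u_\infty\,d\omega\Bigr\|_Q\le\frac Ca\,u(o),$$
with $C$ independent of $a$ and $u$.
\end{lem}
\begin{proof}
Outside $\Omega$, write the metric of the ambient manifold as $dt^2+h_t$, where $t\ge0$ is the distance to $S$. Modify the family $h_t$ for $t\ge\frac12$, so that it equals the round metric pulled back by $\Psi$ for $t\ge1$. Put $\tau=a^{-2}$ and
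$$G_0(t)=a^{-1}\sinh\bigl(a(t-\tau)+\operatorname{arsinh}a\bigr).$$
Let $G$ be a smooth convex function obtained by rounding the corner of $\max(1,G_0)$ inside $]0,2\tau[$. We obtain $M^a$ by attaching $dt^2+G^2h_t$ to $\Omega$. It is complete, and $\{t\ge1\}$ is a hyperbolic end of curvature $-a^2$.

Let $B=\frac12h_t^{-1}\partial_th_t$ and $\alpha=G'/G$. The shape operator of the level sets is $B+\alpha$. By the Riccati and Gauss equations, the radial and tangential blocks of the curvature operator are
$$-(B'+B^2)-2\alpha B-G''/G\qquad\text{and}\qquad G^{-2}\mathrm{Rm}(h_t)-(B+\alpha)\wedge(B+\alpha).$$
By the Codazzi equation, the mixed block is $G^{-1}$ times its value for $G=1$. On $[0,2\tau]$ we have $B>0$, $\alpha\ge0$, $G''\ge0$ and $G=1+O(1/a)$. So the curvature exceeds the original one by at most $O(1/a)$. On $[2\tau,1]$ we have $a\le\alpha\le2a$ and $G''/G=a^2$, so $K\le-a^2+O(a)$. Thus $K<-1$ for large $a$.

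Let $dz$ be the round measure on $S$, let $\theta(t,z)$ be the density of $h_t$, and let $J=G^{n-1}\theta$ be the volume density of $M^a$. The flux of $u$ through each level set vanishes, so $\frac d{dt}\int u\theta\,dz=\int u\,\partial_t\theta\,dz$. Since $\theta=1$ for $t\ge1$, it follows that
\begin{equation}\label{eq_mass}
\int_Su(t,z)\,dz\le C\int_Su(0,z)\,dz\le C'u(o).
\end{equation}
For $p\in Q$ write $k_z(p)\,d\omega=\phi(z)\,dz$; these functions $\phi$ are bounded in $C^2(S)$. Consider
$$\Gamma(t,z)=\phi(z)\int_t^\infty\frac{ds}{J(s,z)},\qquad
Y(t)=\int_S(u\phi+J\Gamma\,\partial_tu)\,dz.$$
We have $\|\Gamma(t,\cdot)\|_{C^2(S)}\le Ca^{-1}G(t)^{1-n}$. As $J\partial_t\Gamma=-\phi$ and $u$ is harmonic,
$$Y'(t)=-G^{-2}\int_Su\,(\Delta_{h_t}\Gamma)\,J\,dz.$$
By (\ref{eq_mass}), $|Y'|\le Ca^{-1}G^{-2}u(o)$, so $Y$ varies by at most $Ca^{-1}u(o)$ on $[0,\infty[$.

At $t=0$, Green's formula in $\Omega$ gives $\int J\Gamma\,\partial_tu\,dz=\int Ju\,\partial_t\tilde\Gamma\,dz$, where $\tilde\Gamma$ is the harmonic extension of $\Gamma(0,\cdot)$ to $\Omega$. Since $|\nabla\tilde\Gamma|\le C/a$, we get $|Y(0)-u(p)|\le Ca^{-1}u(o)$. For $t\ge1$ we have $Y=V+O(|V'|)$, where $V(t)=\int u\phi\,dz$ converges to $\int u_\infty\phi\,dz$. As $V'\to0$ along a sequence, $Y$ has the same limit, and the estimate follows.
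\end{proof}

\subsection{The choice of coordinates at infinity}

Given a diffeomorphism $S\simeq\R^{n-1}\cup\{\infty\}$, let $\omega_y$ be the conditional probability of $\omega$ on the line $\R\times\{y\}$. In view of Proposition \ref{prop_end}, we want to prescribe the averages of the Poisson kernel on these lines. Equidistributing curves by a volume-preserving conjugacy is an idea of D.~Anosov and A.~Katok \cite{AK}.

\begin{lem}\label{lem_lines}
Let $(v_1,\dots,v_m)$ be a partition of $\Omega$, let $\xi\in S$ and $\eps>0$. There exist a diffeomorphism $S\simeq\R^{n-1}\cup\{\infty\}$ and smooth functions $\pi_i(y)\ge0$, constant outside a compact set and with sum $1$, such that:
\begin{enumerate}
\item $\int k_z\,\pi_i(y)\,d\omega$ is within $\eps$ of $v_i$;
\item $k_\infty$ and all the functions $\int k_z\,d\omega_y$ are within $\eps$ of $\operatorname{conv}(\hat v_1,\dots,\hat v_m,k_\xi)$.
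\end{enumerate}
\end{lem}
\begin{proof}
Let $\delta>0$. We choose disjoint smooth closed discs $D_0,\dots,D_N$ in $S$, with complement $D_*$, and a label $i(\alpha)\in\{1,\dots,m\}$ for each $\alpha\in\{0,\dots,N,*\}$, such that $\xi\in D_0$, the map $z\mapsto k_z$ oscillates by less than $\delta$ on each disc, and
\begin{equation}\label{eq_labels}
\omega(D_*)<\delta,\qquad\Bigl\|\sum_{i(\alpha)=i}\int_{D_\alpha}k_z\,d\omega-v_i\Bigr\|_Q<\delta.
\end{equation}
To do so, take $D_0$ very small and cut the rest of $S$ into small cells. Divide each cell into $m$ open parts, the $i$-th of which has measure $\int_{\rm cell}v_i\,d\omega$, and almost fill that part with finitely many discs of label $i$.

We build a model of this situation on $\R^{n-1}\cup\{\infty\}$. Fix a unit vector $e\in\R^{n-2}$. For $1\le\alpha\le N$, let $D'_\alpha$ be the closed unit ball centered at $c_\alpha=(3\alpha,3i(\alpha)e)$. Let $D'_0$ be the complement of a very large open ball, and let $D'_*$ be what remains. Choose points $c_0$ and $c_*$, with $y$-coordinates $3i(0)e$ and $3i(*)e$, whose unit balls lie in $D'_0$ and $D'_*$. Let $\beta_\alpha$ be the translate to $c_\alpha$ of a fixed smooth probability measure supported in the open unit ball.

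Let $\nu$ be a smooth positive measure on the sphere whose conditional probability on every line gives mass at least $1-\delta$ to $D'_0$. We get one by adding to the round measure a large multiple of a smooth measure, compactly supported in $D_0'\cap\R^{n-1}$, which charges every line meeting the closed large ball. Scale $\nu$ so that its mass is less than $\delta$ and than each $\omega(D_\alpha)$. Put
$$\omega'=\nu+\sum_\alpha\mu_\alpha\beta_\alpha,\qquad\mu_\alpha=\omega(D_\alpha)-\nu(D'_\alpha).$$
Then $\omega'(D'_\alpha)=\omega(D_\alpha)$ for all $\alpha$.

By the disc theorem \cite{Palais}, some diffeomorphism carries each $D_\alpha$ to $D'_\alpha$. We may assume that it carries $\omega$ to $\omega'$. Indeed, the difference of the two volume forms is $d\sigma$, and $\sigma$ has integral $0$ on the boundary of each disc. After subtracting an exact form, $\sigma$ restricts to $0$ on these boundaries. The isotopy of J.~Moser \cite{Moser} associated with $\sigma$ then preserves the discs.

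A line meets the supports of measures $\beta_\alpha$ of at most one label $i$, and all the $\beta_\alpha$ of this label have the same marginal in $y$. Therefore $\omega_y$ is either the conditional probability $\nu_y$, or a convex combination of $\nu_y$ and of
$$\sum_{i(\alpha)=i}\mu_\alpha\beta_{\alpha,y}\Big/\sum_{i(\alpha)=i}\mu_\alpha,$$
where $\beta_{\alpha,y}$ is a probability supported in $D_\alpha$. The average of $k_z$ for $\nu_y$ is within $C\delta$ of $k_\xi$, and so is $k_\infty$. By (\ref{eq_labels}), the average for the second measure is within $C\delta$ of $\hat v_i$. Here $C$ depends only on $\sup_z\|k_z\|_Q$ and on the $v_i(o)$. This proves the second point. The first follows from (\ref{eq_labels}) if we take $\pi_i=1$ on $\{|y-3ie|\le1\}$.
\end{proof}

\subsection{Selection of harmonic functions}

\begin{lem}\label{lem_pole}
Let $(v_i)$ be a partition of $\Omega$, let $\xi\in S$ and $\eps>0$. There is an extension $\Omega'$, with a partition $(v'_i)$, such that $\|v'_i-v_i\|_Q<\eps$ and every element of $\cH(\Omega')$ is within $\eps$ of $\operatorname{conv}(\hat v_1,\dots,\hat v_m,k_\xi)$.
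\end{lem}
\begin{proof}
It is enough to obtain errors $O(\eps)$. Take the coordinates of Lemma \ref{lem_lines} and the corresponding manifold $M^a$ of Lemma \ref{lem_collar}, with $a>2$ and $C/a<\eps$. Suppose that $u\in\cH(M^a)$ has a trace independent of $x$ on $\R^{n-1}$. Then the measure $u_\infty\omega$ has mass $1+O(\eps)$, and it is a mixture of the $\omega_y$ and of the Dirac mass at $\infty$. So $u$ is within $O(\eps)$ of the required convex set.

Rescale $M^a$, apply Proposition \ref{prop_end}, and scale back. We get CH-manifolds $M_b$ which contain $\Omega$. Their curvature is at most $-a^2/4$ on the deformed region, so it is less than $-1$ everywhere. By compactness, when $b$ is large, every element of $\cH(M_b)$ is within $\eps$ of a function $u$ as above. Again by compactness, there is a ball $\Omega_b\subset M_b$, of radius at least $b$, such that every element of $\cH(\Omega_b)$ is within $\eps$ of $\cH(M_b)$. Thus $\Omega'=\Omega_b$ has the last property, for all large $b$.

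Extend the functions $\pi_i(y)$ from $\{r\ge0\}$ to smooth nonnegative functions on the whole manifold, with sum $1$. Let $v_{i,b}$ be the harmonic function on $\Omega_b$ with these boundary values. In the rescaled metric, Lemma \ref{lem_metric} gives $|\Delta\pi_i|\le C\ex^{-2r}$ and $\Delta\ex^{-r}\le-2\ex^{-r}$ on $\{r\ge0\}$. By the maximum principle,
$$|v_{i,b}-\pi_i(y)|\le C\ex^{-r}\quad\text{on }\Omega_b\cap\{r\ge0\},$$
with $C$ independent of $b$. Any limit of the $v_{i,b}$ is therefore a bounded harmonic function on $M^a$ with trace $\pi_i(y)$. By Lemmas \ref{lem_collar} and \ref{lem_lines}, it is within $2\eps$ of $v_i$. We take $v_i'=(1-\eps)v_{i,b}+\eps/m$, with $b$ large.
\end{proof}

The unwanted function $k_\xi$ comes from the center of the horospheres. We remove it by applying the lemma a second time, with a well placed center.

\begin{prop}\label{prop_extension}
Let $(v_i)$ be a partition of $\Omega$, and let $\eps>0$. There is an extension $\Omega'$, with a linearly independent partition $(v'_i)$, such that $v'_i(o)=v_i(o)$, $\|v'_i-v_i\|_Q<\eps$, and every element of $\cH(\Omega')$ is within $\eps$ of $\operatorname{conv}(\hat v_1,\dots,\hat v_m)$.
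\end{prop}
\begin{proof}
Let $\delta>0$ be small. Choose $\xi\in S$ and an interior point $p$ with $k_\xi(p)>1/\delta$. Apply Lemma \ref{lem_pole} with $Q\cup\{p\}$ and $\delta$. We get a ball $\Omega^1$, with partition $(v_i^1)$ and Poisson kernel $k^1$. The mean of $k^1_z(p)$ for the harmonic measure is $1$, so $k^1_{\xi'}(p)\le1$ for some $\xi'\in\partial\Omega^1$. On $Q\cup\{p\}$, the function $k^1_{\xi'}$ is within $\delta$ of a convex combination of the $\hat v_i$ and $k_\xi$. Evaluating at $p$, we see that the coefficient of $k_\xi$ is at most $\delta(1+\delta)$. Hence, on $Q$, $k^1_{\xi'}$ is within $O(\delta)$ of $\operatorname{conv}(\hat v_i)$, with a constant independent of $p$.

Now apply Lemma \ref{lem_pole} to $\Omega^1$, $(v_i^1)$, $\xi'$, $Q$ and $\delta$. We get an extension $\Omega'$ such that $\cH(\Omega')$ is within $O(\delta)$ of $\operatorname{conv}(\hat v_i)$, and a partition $(v_i^2)$ within $2\delta$ of $(v_i)$. The functions
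$$v_i'=(1-\sqrt\delta)\bigl(v_i^2-v_i^2(o)\bigr)+v_i(o)$$
form a partition with the right values at $o$. Finally, choose harmonic functions $e_1,\dots,e_{m-1}$, smooth on $\Omega'$ and vanishing at $o$, which are independent modulo the span of the $v'_i$. Put $e_m=-\sum_{i<m}e_i$. For small $t\neq0$, the partition $(v'_i+te_i)$ is linearly independent.
\end{proof}

\section{Martin boundary and harmonic measure}

We use the following theorem of A.~Lazar and J.~Lindenstrauss \cite{LL}: every nonempty metrizable Choquet simplex is affinely homeomorphic to the inverse limit of a sequence of finite-dimensional simplices, with surjective affine bonding maps. It is used in a similar way in \cite{Downarowicz} to realize simplices of invariant measures.

Every such simplex has points which lie in no proper closed face, for instance $\sum_{l\ge1}2^{-l}s_l$ for a dense sequence $(s_l)$.

\begin{thm}\label{thm_main}
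Let $n\ge4$, let $\Sigma$ be a nonempty metrizable Choquet simplex, and let $s_0\in\Sigma$ lie in no proper closed face. There exist an $n$-dimensional CH-manifold $M$ with $K<-1$ and an affine homeomorphism $E:\Sigma\to\cH(M)$ such that $E(s_0)=1$. Moreover, $M$ can be chosen to contain any given ball.
\end{thm}
\begin{proof}
Write $\Sigma$ as the inverse limit of surjective affine maps $T_j:\Sigma_{j+1}\to\Sigma_j$, where $\Sigma_0$ is a point. The projections $p_j:\Sigma\to\Sigma_j$ are onto, so all barycentric coordinates of $p_j(s_0)$ are positive. Let $|\cdot|$ be the $\ell^1$ norm of barycentric coordinates; the maps $T_j$ do not increase it.

We construct balls $\Omega_j$ and injective affine maps $E_j:\Sigma_j\to\cH(\Omega_j)$, with $E_jp_j(s_0)=1$, whose values are smooth and positive on the closed ball. We start from the given ball $\Omega_0$, with $E_0=1$. Suppose $\Omega_j$ and $E_j$ are constructed, and let $Q_j$ be the concentric closed ball of half the radius. By unique continuation there is $\gamma_j\in]0,1]$ such that
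$$\|E_j(s)-E_j(s')\|_{Q_j}\ge\gamma_j|s-s'|\qquad(s,s'\in\Sigma_j).$$
Put $\eps_j=2^{-j}\min(\gamma_0,\dots,\gamma_j)$. Let $e_i$ be the vertices of $\Sigma_{j+1}$, and write $p_{j+1}(s_0)=\sum t_ie_i$. The functions $v_i=t_iE_jT_j(e_i)$ form a partition of $\Omega_j$. Apply Proposition \ref{prop_extension} to it, with $Q_j$ and $\eps_j\min t_i$. Call $\Omega_{j+1}$ the extension, and put $E_{j+1}(e_i)=v_i'/t_i$. Then $E_{j+1}$ has the required properties, and:
\begin{itemize}
\item[(a)] $\|E_{j+1}p_{j+1}(s)-E_jp_j(s)\|_{Q_j}\le\eps_j$ for all $s\in\Sigma$;
\item[(b)] on $Q_j$, every element of $\cH(\Omega_{j+1})$ is within $\eps_j$ of $E_jp_j(\Sigma)$.
\end{itemize}

The union $M$ of the balls $\Omega_j$ is complete and simply connected, with $K<-1$, and the $Q_j$ exhaust it. By (a), the maps $E_jp_j$ converge to a continuous affine map $E:\Sigma\to\cH(M)$, with $E(s_0)=1$ and
$$\|E(s)-E_jp_j(s)\|_{Q_j}\le2^{1-j}\gamma_j.$$
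If $E(s)=E(s')$, then $|p_j(s)-p_j(s')|\le2^{2-j}$. The left-hand side is nondecreasing in $j$, so it vanishes and $s=s'$. By (b), every $u\in\cH(M)$ is within $3\cdot2^{-j}$ of $E(\Sigma)$ on $Q_j$. As $E(\Sigma)$ is compact, it contains $u$. Thus $E$ is a continuous bijection between compact metrizable spaces, hence a homeomorphism.
\end{proof}

\begin{cor}\label{cor_boundary}
Let $n\ge4$.
\begin{enumerate}
\item A topological space is the minimal Martin boundary of an $n$-dimensional CH-manifold with $K\le-1$ if and only if it is nonempty and Polish.
\item If $X$ is compact and metrizable, and $\mu$ is a probability measure of full support on $X$, there is such a manifold with minimal Martin boundary $X$ and harmonic measure $\mu$. Its space of bounded harmonic functions is isomorphic to $L^\infty(X,\mu)$.
\end{enumerate}
\end{cor}
\begin{proof}
The extreme points of a metrizable compact convex set form a $G_\delta$ subset. Conversely, by a theorem of G.~Choquet, every nonempty Polish space is the set of extreme points of a metrizable simplex (cf. \cite{Haydon}). This gives the first point.

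For the second, let $\Sigma$ be the simplex of probability measures on $X$. Its closed faces correspond to the closed subsets of $X$, so we may take $s_0=\mu$. The map $E$ extends to an order isomorphism from the finite positive measures onto the nonnegative harmonic functions. The bounded ones correspond to the measures dominated by a multiple of $\mu$.
\end{proof}

\begin{cor}\label{cor_finite}
For every $n\ge4$ and $m\ge1$, there is an $n$-dimensional CH-manifold with $K\le-1$ on which all positive harmonic functions are bounded, and span a space of dimension exactly $m$. For $m=1$, every positive harmonic function is constant.
\end{cor}
\begin{proof}
Take for $X$ a set of $m$ points.
\end{proof}

\begin{rem}
By \cite{AS}, the curvature of these manifolds is necessarily unbounded below, unless $\Sigma$ is the simplex of probability measures on $\mathbb S^{n-1}$. We do not know which simplices occur in dimension $3$.
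\end{rem}

\end{document}
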